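# Exact series and continuity of the Lyapunov exponent for infinite products of singular random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest Lyapunov exponent of Bernoulli and Markovian products of real $d\times d$ matrices of arbitrary ranks, drawn from a compactly supported law. We determine all the laws at which this exponent is continuous: either it equals $-\infty$, or the support has a dominated splitting of some index $k$, $1\le k\le d$. Neither irreducibility nor simplicity of the exponent is assumed. The case $k=d$ contains the continuity theorem of Avila, Eskin and Viana, of which we obtain a short proof. For every dominated law we also write the exponent as the sum of an exponentially convergent series. We end with two examples.

## 1) Introduction

Disordered chains and linearized chaotic maps both lead to long products of random matrices, whose growth is measured by the largest Lyapunov exponent $\gamma$. Singular factors occur as soon as the model contains an infinite barrier or a projection.

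For two $2\times2$ matrices, one of them singular, Pincus [2] expressed $\gamma$ as a series. Lima and Rahibe [1] computed its terms, extended it to Markovian products, and proved exponential convergence outside the irrational elliptic case. They also raised the question of the continuity of $\gamma$. Fan and Verbitskiy [3] extended the series to any dimension, provided that one matrix has rank one.

For invertible $2\times 2$ matrices, continuity was proved in [4] for Bernoulli products and in [5] for Markovian ones. Avila, Eskin and Viana [6] proved it for invertible Bernoulli products in every dimension; see [7] for a recent Hölder refinement. They leave singular matrices aside, observing that an elliptic product of the kind studied in [1] is discontinuous.

The results for singular matrices are partial. Ruelle's theorem [8] gives analyticity when a single direction dominates. Duarte and Freijo [9] treat products of constant rank. Duarte and Graxinha [10] assume quasi-irreducibility, a simple exponent, and a moment bound that excludes any singular matrix of positive probability. The closest work is that of Duarte, Durães, Graxinha and Klein [11]. They consider finitely many $2\times2$ matrices with non-negative determinants, some singular and some invertible. They show that either one direction dominates, or the family is a limit of families with $\gamma=-\infty$.

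Here we give a necessary and sufficient condition for continuity, for all dimensions and all mixtures of ranks. Wherever $\gamma$ is finite and continuous, we also obtain an exponentially convergent series, with no need for a factor of rank one.

The main difficulty is to bound the time that a perturbed product spends near a slowly growing subspace. From [6] we take the induction on dimension and the passage from two subspaces to their span. Two further ingredients are needed. The first is a decomposition which keeps that span away from the kernels. The second is a comparison with the subspace whose escape is slowest, which replaces the coupling constructions of [6].

Section 2 states the results, and section 3 treats non-dominated products. Section 4 sets up the decomposition. We derive the series in section 5 and prove continuity in section 6. The last section contains the examples.

## 2) Lyapunov exponent, general statements

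Let $S$ be a finite set of states. A *letter* from $a$ to $b$ is a triple $e=(a,b,A)$, where $a,b\in S$ and $A$ is a real $d\times d$ matrix. A *word* is a non-empty finite sequence of letters, each starting where the previous one ends. We use the same symbol for a word and for its product $A_n\cdots A_1$.

A *law* $\mu$ assigns to each state $a$ a compactly supported probability $\mu_a$ on the letters starting at $a$. Drawing letters successively gives states $a_0,a_1,\dots$ and products $P_n=A_n\cdots A_1$, with $P_0=I$. We assume that the chain $(a_n)$ is irreducible, and call $\pi$ its stationary distribution. Bernoulli products are the case of a single state.

We use the subadditive and multiplicative ergodic theorems, which hold for singular matrices [12]. Almost surely, from any initial state,
$$\gamma(\mu)=\lim_{n\to\infty}\frac1n\log\|P_n\|=\inf_n\frac1n\,\mathbb E_\pi\log\|P_n\|\in[-\infty,\infty).\tag{2.1}$$
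Norms are Euclidean. By Fatou's lemma, for every state $a$,
$$\limsup_n\frac1n\,\mathbb E_a\log\|P_n\|\le\gamma(\mu).\tag{2.2}$$

The *support* $K$ of $\mu$ is the union of the supports of the $\mu_a$. Let $K_\varepsilon$ be the set of letters $(a,b,A')$ such that $\|A'-A\|\le\varepsilon$ for some $(a,b,A)\in K$. Words in $K_\varepsilon$ are called *$\varepsilon$-words*.

We use the topology of [6]: $\mu'\to\mu$ means that each $\mu'_a\to\mu_a$ weakly and that, for every $\varepsilon>0$, the support of $\mu'$ eventually lies in $K_\varepsilon$. By (2.1), $\gamma$ is upper semicontinuous. It is therefore continuous wherever it equals $-\infty$.

A *past* $\omega^-$ is a left-infinite sequence of consecutive letters of $K$, and a *future* $\omega^+$ is a right-infinite one. Both form compact spaces in the product topology. We write $m(P|_E)$ for the minimum of $\|Px\|$ over unit vectors $x\in E$.

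**Definition 2.1:** Let $1\le k\le d$. The set $K$ is *$k$-dominated* if there are continuous families of $k$-planes $E(\omega^-)$ and $(d-k)$-planes $F(\omega^+)$, and constants $C>0$ and $0<\theta<1$, with the following properties.

- For a letter $e$ with matrix $A$, we have $AE(\omega^-)=E(\omega^-e)$ and $AF(e\omega^+)\subset F(\omega^+)$.
- If $\omega^-$ ends where $\omega^+$ starts, then $\mathbb R^d=E(\omega^-)\oplus F(\omega^+)$, and the product $P$ of the first $n$ letters of $\omega^+$ satisfies
$$\|P|_{F(\omega^+)}\|\le C\theta^n\,m(P|_{E(\omega^-)}).\tag{2.3}$$

We call $\mu$ *dominated* if $K$ is $k$-dominated for some $k$.

This is the usual dominated splitting, with the trivial index $k=d$ allowed. That index means that all the matrices are invertible.

**Theorem 2.2:** For any law $\mu$, the following are equivalent.

(a) $\gamma(\mu)$ is finite and $\gamma$ is continuous at $\mu$.

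(b) $\gamma$ is finite on a neighbourhood of $\mu$.

(c) $\mu$ is dominated.

If $K$ is finite and these conditions fail, then $\mu$ is a limit of laws with $\gamma=-\infty$ having at most $(2^{d^2}+1)\,\#K+d$ letters.

**Theorem 2.3:** If $\mu$ is dominated, there are $C>0$ and $0<\vartheta<1$ such that
$$\gamma=G_0+\sum_{n=0}^\infty(G_{n+1}-G_n),\qquad|\gamma-G_n|\le C\vartheta^n.\tag{2.4}$$
Here $G_n$ is the average over words of length $n+1$ given in (5.1).

**Remark 2.4:** Suppose that all words of length at least $n$ have the same rank $k\ge1$, as happens for invertible matrices. Then $K$ is $k$-dominated: take for $E$ the image of the last $n$ letters and for $F$ the kernel of the first $n$. The same holds for the exterior powers of order at most $k$, and the higher ones have exponent $-\infty$. Hence *all* the Lyapunov exponents are continuous at such a law, even under perturbations that change the ranks. For other dominated laws we treat only the largest exponent.

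**Remark 2.5:** The continuity statement covers, in particular, variations of the entries and of the positive probabilities of a fixed number of matrices. The discontinuity statement allows new letters close to the old ones. In this respect it does not contain the theorem of [11], where the number of letters is fixed.

## 3) The case of non-dominated products

It is clear that (a) implies (b). We now suppose that $\mu$ is not dominated, and construct a word with product zero from nearby letters. The stretching argument below goes back to Mañé [13]; Bochi and Morris [14] prove related results for the lower spectral radius of invertible matrices.

Fix $0<\varepsilon<1/2$. Let $J_1,\dots,J_{d^2}$ be the matrix units, and put
$$g(v)=(I+v_1J_1)\cdots(I+v_{d^2}J_{d^2}),\qquad v\in[-\eta,\eta]^{d^2}.$$
Choose $\eta>0$ so that $\|g(v)-I\|\le\varepsilon$ on this cube. By the inverse function theorem, the matrices $g(v)$ cover a ball $\|g-I\|\le\eta'$ with $\eta'>0$. Let $K^0$ consist of $K$ and of the letters $(a,b,g(v)A)$, where $(a,b,A)\in K$ and $v$ is a vertex of the cube.

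**Proposition 3.1:** Let $K'\supset K^0$ be a set of letters whose words have minimal rank $k\ge1$. Then this minimal rank can be lowered by adding one letter $(a,b,A')$, where $\|A'-A\|\le\varepsilon\max(1,\|A\|)$ for some $(a,b,A)\in K'$.

*Proof.* We assume the contrary and show that $K$ is $k$-dominated.

Let $\mathcal E_a^*$ be the set of images of the $K'$-words of rank $k$ ending at $a$. Let $\mathcal F_a^*$ be the set of kernels of those starting at $a$. These sets are non-empty by irreducibility. By minimality of $k$, a letter of $K'$ from $a$ to $b$ maps $\mathcal E_a^*$ into $\mathcal E_b^*$ and pulls $\mathcal F_b^*$ back into $\mathcal F_a^*$.

For a unit vector $x\in E\in\mathcal E^*_a$, a plane $F\in\mathcal F_a^*$ and a letter $(a,b,A)\in K'$, we have
$$\operatorname{dist}(x,F)>\varepsilon,\qquad\|Ax\|>\varepsilon.\tag{3.1}$$
Indeed, write $E=\operatorname{Im}Q$ and $F=\ker Q'$. If the first inequality fails, some $g$ with $\|g-I\|\le\varepsilon$ sends $x$ into $F$. Multiplying the last letter of $Q$ by $g$ then gives a word $Q'gQ$ of rank less than $k$. If the second fails, the word $(A-Axx^T)Q$ has rank less than $k$.

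Let $\mathcal E_a^\circ\subset\mathcal E_a^*$ consist of the images of those words whose last letter is in $K$. Take a $K$-word $P=A_n\cdots A_1$ from $a$ to $b$, and planes $E\in\mathcal E_a^\circ$ and $F'\in\mathcal F_b^*$. We claim that
$$g_nA_n\cdots g_1A_1g_0\,x\notin F'\quad\text{if }0\ne x\in E\text{ and all }\|g_i-I\|\le\eta'.\tag{3.2}$$

Write $g_i=g(v^i)$, and consider the determinant of the induced map $E\to\mathbb R^d/F'$ as a function on $[-\eta,\eta]^{(n+1)d^2}$. It is affine in each coordinate, because each coordinate enters through a term of rank one.

Along an edge of this cube, only one factor $g_i$ varies, and the others come from vertices. The factors to its right map $E$ isomorphically onto a member of $\mathcal E^*$. Those to its left pull $F'$ back to a member of $\mathcal F^*$. By (3.1), the determinant does not vanish on the edge. It therefore has the same sign at all the vertices, hence on the whole cube. This proves (3.2).

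Let $E_i$ and $F_i$ be the image of $E$ and the pull-back of $F'$ at time $i$ along $P$. By (3.1), the projection $\Pi_i$ onto $F_i$ along $E_i$ has norm at most $2/\varepsilon$. For unit vectors $x\in E$ and $f\in F_0$, take
$$g_0=I+\eta'fx^T,\qquad g_i=I+\tfrac12\varepsilon\eta'\,\Pi_i\quad(0<i<n).$$
Put $\theta=(1+\varepsilon\eta'/2)^{-1}$. Just before $g_n$ acts, the image of $x$ is $w=Px+\eta'\theta^{1-n}Pf$. Since $g_n$ is arbitrary, (3.2) gives $\eta'\|w\|\le\operatorname{dist}(w,F')\le\|Px\|$. Hence
$$\|P|_{P^{-1}F'}\|\le C\theta^n\,m(P|_E).\tag{3.3}$$

It remains to construct the continuous families. A unit vector of another plane $\tilde E\in\mathcal E_a^\circ$ can be written $x+f$, with $x\in E$, $f\in F_0$, $\|x\|\ge\varepsilon$ and $\|f\|\le2/\varepsilon$. By (3.3), $P\tilde E$ is within $O(\theta^n)$ of $PE$.

Similarly, let $x+f$ be a unit vector of $P^{-1}\tilde F'$, where $\tilde F'\in\mathcal F_b^*$. Applying (3.3) to both $F'$ and $\tilde F'$ gives $\|Px\|=O(\theta^n)\,m(P|_E)$, so $\|x\|=O(\theta^n)$. Thus $P^{-1}\tilde F'$ is within $O(\theta^n)$ of $P^{-1}F'$.

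Fix one member of $\mathcal E_a^\circ$ and one of $\mathcal F_a^*$ for each $a$. Push the former by the last $n$ letters of $\omega^-$, and pull the latter back by the first $n$ letters of $\omega^+$. We obtain two uniformly Cauchy sequences of continuous functions. Their limits satisfy Definition 2.1, since (3.1) and (3.3) pass to the limit as weak inequalities. ∎

Starting from $K^0$ and applying the proposition at most $d$ times, we obtain a word with product zero whose letters lie in $K_{O(\varepsilon)}$. Modify $\mu$ by giving each of these letters a small positive probability. The new law has $\gamma=-\infty$ by (2.1), and it can be taken arbitrarily close to $\mu$. This proves that (b) implies (c), together with the bound on the number of letters.

## 4) Decomposition of the slow subspace

For any law with finite $\gamma$, define the *slow subspace*
$$H_a=\Big\{x:\ \limsup_n\tfrac1n\log\|P_nx\|<\gamma\ \text{ almost surely, starting from }a\Big\}.$$
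By the Markov property, almost every letter from $a$ to $b$ maps $H_a$ into $H_b$. This is a closed condition, so it holds on all of $K$.

From now on, vectors and subspaces are attached to a state, which we omit from the notation. For a vector $z$ we write
$$|z|=\operatorname{dist}(z,H_a).$$

The sequence $\frac1n\log\|P_n|_H\|$ converges almost surely to a constant. Using a basis of $H_a$, we see that this constant is less than $\gamma$. Fix a real number $\gamma_*$ strictly between the two. By bounded convergence,
$$\frac1T\,\mathbb E_a\log\big(\|P_T|_{H_a}\|+e^{\gamma_*T}\big)\longrightarrow\gamma_*.\tag{4.1}$$

The next lemma adapts an argument of Furstenberg and Kifer [15].

**Lemma 4.1:** Let $\mathcal Q$ be a compact set of lines in the spaces $\mathbb R^d/H_a$. Suppose that every letter of $K$ maps each line of $\mathcal Q$ at its initial state onto a line of $\mathcal Q$. Then
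$$\frac1T\,\mathbb E_a\log\frac{|P_Tz|}{|z|}\longrightarrow\gamma,$$
uniformly over the vectors $z$ that represent lines of $\mathcal Q$.

*Proof.* The upper bound follows from (2.2). Suppose that the uniform lower bound fails. The letters act continuously on $\mathcal Q$, and $\log(|Az|/|z|)$ is continuous there. Time averages of the induced chain therefore accumulate on a stationary measure for which this function has mean less than $\gamma$.

Birkhoff's theorem, applied to a suitable ergodic component, gives $a$ and $z\notin H_a$ such that $\lim\frac1n\log|P_nz|<\gamma$ almost surely. The limit of $\frac1n\log\|P_nz\|$ exists by the multiplicative ergodic theorem. It equals $\gamma$ with positive probability, since $z\notin H_a$.

On that event, $|P_nz|/\|P_nz\|\to0$. So for each $T$ and all large $n$,
$$\log\|P_{n+T}z\|-\log\|P_nz\|\le\log\big(\|A_{n+T}\cdots A_{n+1}|_H\|+e^{\gamma_*T}\big).$$
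Averaging over $n$ gives $T\gamma\le\mathbb E_\pi\log(\|P_T|_H\|+e^{\gamma_*T})$. This contradicts (4.1). ∎

In the rest of this section, and in sections 5 and 6, $K$ is $k$-dominated. The positive constants $c,C,C_0,C_1,\dots$ depend only on $\mu$.

Let $\mathcal E_a$ and $\mathcal F_a$ be the compact sets of planes $E(\omega^-)$ and $F(\omega^+)$ at the state $a$. The angles between their members are bounded below.

Let $P$ be a $K$-word of length $n$ from $a$ to $b$. Take $E\in\mathcal E_a$ and $F'\in\mathcal F_b$, and put $m=m(P|_E)$. Then $F=P^{-1}F'$ belongs to $\mathcal F_a$, and
$$m\ge c^n,\qquad\|P|_F\|\le C\theta^nm,\qquad\|P\|\le C\|P|_E\|.\tag{4.2}$$
In particular, $\gamma$ is finite. Moreover, $P$ induces an isomorphism $\mathbb R^d/F\to\mathbb R^d/F'$ that multiplies lengths by at least $cm$.

**Proposition 4.2:** For all $E\in\mathcal E_a$ and $F\in\mathcal F_a$,
$$H_a=(H_a\cap E)\oplus(H_a\cap F).$$
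The dimension of the first summand does not depend on $a$ or $E$.

*Proof.* Let $q(\omega^+)$ be the dimension of the image of $H$ in $\mathbb R^d/F(\omega^+)$. This function is lower semicontinuous, so it takes its maximum on all the futures beginning with a suitable word. Also $q(e\omega^+)\le q(\omega^+)$. By irreducibility, every future is a tail of one that begins with that word. Hence $q$ is constant.

It follows that $H_a\cap F$ depends continuously on $F\in\mathcal F_a$. Its orthogonal complement $U(F)$ in $H_a$ has dimension $q$. By compactness, the angle between $U(F)$ and $F$ is bounded below.

Now let $E=E(\omega^-)$, and let $P$ consist of the last $n$ letters of $\omega^-$. By (4.2), $P\,U(P^{-1}F)$ is a $q$-plane in $H_a$ whose unit vectors are within $O(\theta^n)$ of $E$. Letting $n\to\infty$ gives $\dim(H_a\cap E)\ge q$. Since $\dim(H_a\cap F)=\dim H_a-q$, the result follows. ∎

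We introduce three 1-Lipschitz functions:
$$s(z)=\inf_{F\in\mathcal F_a}\operatorname{dist}(z,F),\quad N(z)=\inf_{F\in\mathcal F_a}\operatorname{dist}(z,H_a+F),\quad u(z)=\inf_{E\in\mathcal E_a}\operatorname{dist}(z,E).$$
Note that $N(z)\le\min(s(z),|z|)$ and $N(z+x)\ge N(z)-|x|$.

By Proposition 4.2, the isomorphism $\mathbb R^d/F\to\mathbb R^d/F'$ maps the image of $H_a$ *onto* that of $H_b$. Together with (4.2), this gives
$$s(Pz)\ge cm\,s(z),\qquad N(Pz)\ge cm\,N(z),\qquad u(Pz)\le C\theta^nm\|z\|.\tag{4.3}$$

The projection onto $E$ along $F$ is uniformly bounded and preserves $H_a$. Hence $\|x\|\le Cs(x)$ and $|x|\le CN(x)$ for $x\in E$. Approximating an arbitrary $z$ by such an $x$, we get, with $C_0\ge1$,
$$\|z\|\le C_0\big(s(z)+u(z)\big),\qquad|z|\le C_0\big(N(z)+u(z)\big).\tag{4.4}$$

For $z\neq0$, put $\kappa(z)=\|z\|/s(z)$. Combining (4.3) and (4.4) gives a constant $C_1\ge C_0$ such that
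$$\kappa(Pz)\le C_1\big(1+\theta^n\kappa(z)\big),\qquad\frac{u(Pz)}{\|Pz\|}\le C_1\theta^n\kappa(z),\qquad\frac{|Pz|}{N(Pz)}\le C_1\Big(1+\frac{|z|}{N(z)}\Big),\tag{4.5}$$
whenever the right-hand sides are finite. For the last inequality, one may take $z$ orthogonal to $H_a$.

Fix $\rho>0$. The vectors with $0<|z|\le e^\rho N(z)$, and all their images, satisfy $|z|\le C_1(1+e^\rho)N(z)$. By (4.3), Lemma 4.1 applies to the closure of the set of lines they define. Therefore
$$\frac1T\,\mathbb E_a\log\frac{N(P_Tz)}{N(z)}\longrightarrow\gamma\quad\text{uniformly for }0<|z|\le e^\rho N(z).\tag{4.6}$$

## 5) Lyapunov exponent: explicit formula

We prove Theorem 2.3 by the contraction method of Le Page [16]. We apply it to a quotient, as Peres [17] did for invertible matrices.

Let $l$ be the multiplicity of $\gamma$ among the Lyapunov exponents. The singular values of $P_n$ agree, up to bounded factors, with those of $P_n|_E\oplus P_n|_F$. By (4.2), $l\le k$, and the $k$ largest exponents are those of $P_n|_E$, for any $E\in\mathcal E_{a_0}$.

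Write $\hat P=\wedge^lP$ and $\hat E=\wedge^lE$. The products $\hat P_n$ have the simple largest exponent $l\gamma$. Let $\hat H_a$ be their slow subspaces. In this section only, $|z|$ denotes the distance to $\hat H_a$.

For each $a$, choose $E_a\in\mathcal E_a$, for instance the invariant subspace belonging to the $k$ eigenvalues of largest modulus of a word from $a$ to $a$. By the previous paragraph, there is $z_a\in\hat E_a\setminus\hat H_a$. We define
$$G_n=\frac1l\,\mathbb E_\pi\log\frac{|\hat P_{n+1}z_{a_0}|}{|\hat P_nz_{a_0}|}.\tag{5.1}$$
When $K$ is finite, this is a finite sum.

The dimension of $\hat E(\omega^-)\cap\hat H$ is upper semicontinuous, so it takes its minimum on all the pasts ending with a suitable word. It does not decrease when a letter is appended, and every past can be continued so as to end with that word. Hence this dimension is constant.

The images of the spaces $\hat E(\omega^-)$ modulo $\hat H$ therefore vary continuously, and the letters map them isomorphically onto one another. Thus (5.1) is well defined, and Lemma 4.1 applies to the set $\mathcal Q$ of lines in these images. In particular, the Cesàro means of $G_n$ tend to $\gamma$.

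Choose $\lambda<2l\gamma$ larger than the exponent of $\wedge^2\hat P_n$. Let $\varrho$ denote the sine of the angle between two lines of $\mathcal Q$ at the same state. For $|z|=|z'|=1$,
$$\varrho(\hat P_Tz,\hat P_Tz')\le e^\xi\varrho(z,z'),\qquad e^\xi=\frac{\|\wedge^2\hat P_T\|+e^{\lambda T}}{|\hat P_Tz|\,|\hat P_Tz'|}.$$
By Lemma 4.1, we can fix $T$ so that $\mathbb E_a\xi\le-1$ for all such pairs. Since $\xi$ is uniformly bounded, $\mathbb E_ae^{\nu\xi}\le1-\nu/2$ for some small $\nu\in(0,1)$. Iterating, and using $\varrho\le\varrho^\nu$, we obtain $\vartheta<1$ such that
$$\mathbb E_a\,\varrho(\hat P_nz,\hat P_nz')\le C\vartheta^n.\tag{5.2}$$

By stationarity, $G_n$ can be computed from the letters numbered $2,\dots,n+2$ and the initial vector $z_{a_1}$. Then $G_{n+1}$ is the same expression with the initial vector $\hat A_1z_{a_0}$. The functions $\log(|\hat Az|/|z|)$ are uniformly Lipschitz on $\mathcal Q$, so (5.2) gives $|G_{n+1}-G_n|\le C\vartheta^n$. This proves Theorem 2.3.

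## 6) Continuity at dominated laws

We now prove that (c) implies (a). Let $\mu'$ be a law close to $\mu$, supported in $K_\varepsilon$. We write $\mathbb E'$ for its expectation from the state under consideration. The objects $H,s,N,u,\gamma,\gamma_*$ still refer to $\mu$.

Let $L\ge2$ bound the norms of the matrices in $K_1$. For $\varepsilon\le 1$, an $\varepsilon$-word of length $n$ differs from a $K$-word by at most $nL^n\varepsilon$.

### a) Good subspaces

By (4.5), $K$-words map $\{\kappa\le3C_1\}$ into $\{\kappa\le4C_1^2\}$. Those of a suitable length $n_0$ map it into $\{\kappa\le2C_1\}$. For small $\varepsilon_0$, the $\varepsilon_0$-words of length $n_0$ therefore preserve $\{\kappa\le3C_1\}$. Cutting a word into blocks, we see that all $\varepsilon_0$-words map this set into $\{\kappa\le C_2\}$, where $C_2=5C_1^2$.

A vector is *good* if it and all its images under $\varepsilon_0$-words are non-zero and satisfy $\kappa\le C_2$. A subspace is good if its non-zero vectors are good. We always take $\varepsilon\le\varepsilon_0$, so images of good vectors are good. If $\varepsilon_0$ was chosen small enough, (4.3) also gives $c_0\in(0,1)$ such that
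$$\|Az\|\ge c_0\|z\|\quad\text{for good }z\text{ and letters of }K_{\varepsilon_0}.\tag{6.1}$$
We put $\Lambda=\log(L/c_0)$.

Define the *depth* $D$ and the deviation $\Delta$ from $H$ by
$$D(z)=\log\frac{\|z\|}{N(z)}\in[0,\infty],\qquad D(X)=\min_{0\ne z\in X}D(z),\qquad\Delta(X)=\max_{0\ne z\in X}\frac{|z|}{\|z\|}.$$

There is a constant $C_3$ such that the following facts hold for all $R\ge1$ and $n\ge1$, once $\varepsilon$ is small enough in terms of $R$ and $n$. In each of them, $P$ is an $\varepsilon$-word.

**(F1)** If $\kappa(z)\le C_2e^R$ and $P$ has any length at least $C_3R$, then $Pz$ is good and $u(Pz)\le e^{-R}\|Pz\|$.

**(F2)** Let $P$ have length $n$. If $\kappa(z)\le e^R$, then $\|Pz\|\ge e^{-R-C_3n}\|z\|$. If $D(z)\le R$, then $D(Pz)\le R+C_3n$.

**(F3)** If $X$ is good and $P$ has length $n$, then $\Delta(PX)\le e^{C_3n}(\Delta(X)+\varepsilon)$.

**(F4)** If $D(X)>R$ and $u\le e^{-R}$ on the unit vectors of $X$, then $\Delta(X)\le2C_0e^{-R}$.

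For (F1), choose $n_1=O(R)$ with $C_1C_2\theta^{n_1}e^{2R}\le1/2$. By (4.5) and continuity, the $\varepsilon$-words of length $n_1$ give $\kappa(Pz)\le3C_1$ and $u(Pz)\le e^{-R}\|Pz\|$. For a word of length at least $2n_1$, apply this to its first and to its last $n_1$ letters. Fact (F2) follows from (4.3) and continuity, (F3) from the invariance of $H$ and (6.1), and (F4) from (4.4).

**Lemma 6.1:** Let $\rho,\eta>0$. For every large $T$ there is $\delta>0$ with the following property. For every $R$, every $\mu'$ close enough to $\mu$, and all unit vectors $y,z$:

(i) $\mathbb E'\log\|P_T\|\le T(\gamma+\eta)$;

(ii) $\mathbb E'\log\|P_Ty\|\le T(\gamma_*+\eta)$ if $|y|\le\delta$;

(iii) $\mathbb E'\log N(P_Tz)\ge\log N(z)+T(\gamma-\eta)$ if $D(z)\le R$ and $|z|\le e^\rho N(z)$.

The neighbourhood of $\mu$ may depend on $R$, but $T$ and $\delta$ do not.

*Proof.* Take $\delta=e^{\gamma_*T}L^{-T}$, so that $\|P_Ty\|\le\|P_T|_H\|+e^{\gamma_*T}$ in (ii). For $\mu$ and large $T$, (2.2), (4.1) and (4.6) give the required bounds with $\eta/2$ in place of $\eta$.

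Now fix $T$ and $R$. For small $\varepsilon$, the functions
$$\log\|P\|,\qquad\log(\|P|_H\|+e^{\gamma_*T}),\qquad\log N(Pz)$$
are finite and continuous on the compact set formed by the $\varepsilon$-words of length $T$ and the unit vectors with $D(z)\le R$. Their expectations therefore converge as $\mu'\to\mu$, uniformly in $z$. ∎

Note that the last condition in (iii) is automatic when $D(z)\le\rho$.

### b) Escape times

We write $X_t=P_tX$ and $y_t=P_ty$.

**Proposition 6.2:** For each $j\ge1$ there are constants $\rho_j\ge\log(4C_0)$ and $B_j\ge1$ with the following property. Call a $j$-plane *free* if its depth is at most $\rho_j$, and let $\tau(Y)$ be the first $t\ge0$ at which $Y_t$ is free. Then, for every $R\ge1$ and every $\mu'$ close enough to $\mu$ in terms of $R$,
$$\mathbb E'\tau(Y)\le B_jR\quad\text{for all good }j\text{-planes }Y\text{ with }D(Y)\le R.$$

We first draw a consequence, which is needed in the induction. A *cycle* starts from a good free $j$-plane $Z$. It consists of $T$ steps, followed by the waiting time $W\ge0$ until the plane is free again.

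**Lemma 6.3:** Suppose that Proposition 6.2 holds for $j$, and let $\eta>0$. For every large $T$ and every $\mu'$ close enough to $\mu$, we have $\mathbb E'W\le\eta T$, uniformly in $Z$.

*Proof.* By (F2), $D(Z_T)\le\rho_j+C_3T$. Apply the proposition with the finitely many values $R=1,\dots,\lceil\rho_j+C_3T\rceil$. This gives $\mathbb E'W\le B_j(1+\mathbb E'D(Z_T))$. Parts (i) and (iii) of Lemma 6.1, with $\eta/(4B_j)$ in place of $\eta$, give $\mathbb E'D(Z_T)\le\rho_j+\eta T/(2B_j)$. The claim follows for large $T$. ∎

We shall also use Foster's drift bound. Suppose that the conditional mean increment of a non-negative process is at most $-1$ at each step before a stopping time. Then the mean of that time is at most the initial mean of the process.

*Proof of Proposition 6.2.* We use descending induction on $j$. For $j>k$ there is nothing to prove, since every $j$-plane meets the planes $F$ non-trivially and so none is good. Assume the result for $j+1$.

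Put $\Gamma=\gamma-\gamma_*$, and choose $\eta\in(0,1]$ with $(2+\Lambda)\eta\le\Gamma/2$. Choose $T$ so large that Lemma 6.1 holds with $\rho=\rho_{j+1}$, Lemma 6.3 holds for $j+1$, and
$$\Gamma T/2\ge\rho_{j+1}+2.$$
Decrease the number $\delta$ of Lemma 6.1 until
$$4\delta\,e^{\rho_{j+1}+2C_3T}\le1,\tag{6.2}$$
and set $\rho_j=\log(2C_0/\delta)$. We assume $\varepsilon\le\delta$.

It suffices to treat $R\ge\rho_j$. The constants in $O(R)$ below are independent of $R$, of $\mu'$ and of the planes involved.

Fix a good $j$-plane $Y$ at a state $a$, with $D(Y)\le R$. Call a good $j$-plane $X$ *deep* if it is at the same state $a$ and $\Delta(X)\le e^{-R}/(4C_2)$.

**Step 1.** *Let $X$ be deep, and move $X$ and $Y$ by the same letters. Then $\sigma=\min(\tau(X),\tau(Y))$ satisfies $\mathbb E'\sigma=O(R)$.*

Choose a unit vector $y\in Y$ with $N(y)\ge e^{-R}$, and put $Z=X+\mathbb Ry$. Let $z=x+\lambda y$ with $x\in X$.

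- If $\|x\|\ge2C_2|\lambda|$, then $s(z)\ge s(x)-|\lambda|\ge\|x\|/(2C_2)$.
- Otherwise, $s(z)\ge N(z)\ge|\lambda|e^{-R}-|x|\ge|\lambda|e^{-R}/2$.

In both cases,
$$s(x+\lambda y)\ge\frac{e^{-R}}{6C_2}\big(\|x\|+|\lambda|\big).\tag{6.3}$$
This is the estimate that prevents a singular letter from collapsing $Z$. It shows that $\dim Z=j+1$, that $\kappa\le6C_2e^R$ on $Z$, and that $\operatorname{dist}(y,X)\ge e^{-R}/(6C_2)$.

Define
$$\Phi_t=\log\frac{\|y_t\|}{\operatorname{dist}(y_t,X_t)}\ge0.$$
By (F1), there is $n=O(R)$ such that, for all $t\ge n$, $Z_t$ is a good $(j+1)$-plane and $u\le e^{-R}$ on its unit vectors. By (F2), $D(Z_n)$ and $\Phi_n$ are $O(R)$. By (6.1), $\Phi_{t+1}\le\Phi_t+\Lambda$ for $t\ge n$. By (F4),
$$\Delta(X_t)\le\delta\quad\text{and}\quad|y_t|\le\delta\|y_t\|\qquad\text{for }n\le t<\sigma.\tag{6.4}$$

Let $t_0$ be the first time $t\ge n$ at which $Z_t$ is free, and let $t_1,t_2,\dots$ be the ends of the cycles that follow. By the induction hypothesis, $\mathbb E't_0$ and $\mathbb E'\Phi_{t_0}$ are $O(R)$.

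Condition on the history up to a time $t=t_i<\sigma$. Take a unit vector $z\in Z_t$ with $D(z)\le\rho_{j+1}$, and let $P$ be the product of the next $T$ letters. By (F2), (F3), (6.2) and (6.4),
$$\operatorname{dist}(Pz,PX_t)\ge|Pz|-\Delta(PX_t)\|Pz\|\ge\tfrac12N(Pz)>0.$$
Since $Z_t/X_t$ has dimension one,
$$\frac{\operatorname{dist}(Py_t,PX_t)}{\operatorname{dist}(y_t,X_t)}=\frac{\operatorname{dist}(Pz,PX_t)}{\operatorname{dist}(z,X_t)}\ge\tfrac12N(Pz).$$
By Lemmas 6.1 and 6.3, the conditional mean of $\Phi_{t_{i+1}}-\Phi_{t_i}$ is therefore at most
$$T(\gamma_*+\eta)-T(\gamma-\eta)+\rho_{j+1}+\log2+\Lambda\eta T\le-1.$$
The drift bound shows that the mean number of cycles begun before $\sigma$ is $O(R)$. Each cycle has conditional mean length at most $2T$. This proves Step 1.

**Step 2.** *Let $X$ be any good $j$-plane, at any state. The first time $\zeta$ at which $X_t$ is free or deep satisfies $\mathbb E'\zeta=O(R)$.*

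Put $R'=R+\log(16C_0C_2)+C_3\,\#S$. By (F1), after $O(R)$ steps we have $u\le e^{-R'}$ on the unit vectors of $X_t$.

Suppose that $\rho_j<D(X_t)\le R'$ at such a time, and let $z\in X_t$ be a unit vector of minimal depth. By (4.4), $|z|\le2C_0N(z)\le\delta$. Parts (ii) and (iii) of Lemma 6.1 apply to $z$. They show that the conditional mean of $D(X_{t+T})-D(X_t)$ is at most $-(\Gamma-2\eta)T\le-1$.

So, after a mean time $O(R)$, the plane is free or has depth greater than $R'$. In the second case, $\Delta\le2C_0e^{-R'}$ by (F4). The chain then visits $a$ within $\#S$ steps, with a probability that is bounded below for $\mu'$ near $\mu$. At that visit the plane is deep, by (F3), provided that $\varepsilon$ is small.

If this attempt fails, we start again from the current plane. Each attempt has conditional mean length $O(R)$ and a conditional probability of success bounded below. This proves Step 2.

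**Step 3.** *Comparison with the slowest plane.*

For $0<\beta<1$, define on good $j$-planes
$$h(X)=\mathbb E'\sum_{0\le t<\tau(X)}\beta^t.$$
This function is bounded and vanishes on free planes. For every finite stopping time $\tau'\le\tau(X)$, the strong Markov property gives
$$h(X)\le\mathbb E'\tau'+\mathbb E'h(X_{\tau'}).\tag{6.5}$$

Let $M$ be the supremum of $h$ over all good $j$-planes at all states. Let $M_*$ be its supremum over the deep planes, with $M_*=0$ if there are none. Step 2 and (6.5) give
$$M\le M_*+O(R).\tag{6.6}$$
If there is no deep plane, this already shows that $h(Y)=O(R)$.

Otherwise, take a deep plane $X$ and apply (6.5) to both $X$ and $Y$, at the time $\sigma$ of Step 1. At that time one of the two planes is free, so $h(X_\sigma)+h(Y_\sigma)\le M$. Hence
$$h(X)+h(Y)\le2\,\mathbb E'\sigma+M\le M_*+O(R).$$
Taking the supremum over deep $X$ and cancelling the finite number $M_*$, we get $h(Y)=O(R)$.

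This bound does not depend on $\beta$. Letting $\beta\to1$ completes the induction. ∎

### c) End of the proof of Theorem 2.2

Take $E\in\mathcal E_a$. By (4.2), $E$ is not contained in $H_a$. By (4.4), a unit vector $z\in E\setminus H_a$ is good and has finite depth.

Fix $\eta>0$. Take $T$ large, and then $\mu'$ close to $\mu$. The first time $t_0$ at which the line $\mathbb Rz_t$ is free has finite mean, by Proposition 6.2. Let $t_1,t_2,\dots$ be the ends of the cycles that follow.

By Lemma 6.1(iii), Lemma 6.3 and (6.1), each cycle increases the mean of $\log\|z_t\|$ by at least
$$T(\gamma-\eta)-\rho_1-\eta T\log(1/c_0).$$
Moreover,
$$t_i\ge iT,\qquad\mathbb E'(t_i-iT)\le\mathbb E't_0+i\eta T,\qquad\|z_{t_i}\|\le L^{t_i-iT}\|P_{iT}\|.$$
We take logarithms and expectations in the last inequality, divide by $iT$, and let $i\to\infty$. By (2.2), applied to $\mu'$,
$$\gamma(\mu')\ge\gamma(\mu)-(1+\Lambda)\eta-\rho_1/T.$$
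Since $\eta$ and $1/T$ can be arbitrarily small, $\gamma$ is lower semicontinuous at $\mu$. It is also upper semicontinuous, so Theorem 2.2 is proved. ∎

## 7) One parameter families of products: two examples

**Example I: the binary products of Lima and Rahibe**

Let $A=\operatorname{diag}(\lambda,0)$ with $\lambda\ne0$, and let $B$ be invertible. All transitions between $A$ and $B$ have positive probability. Write $b_{11}(n)$ for the first entry of $B^n$. The only possible index is $k=1$. The law is dominated exactly when
$$B\text{ has eigenvalues of distinct moduli}\quad\text{and}\quad\inf_{n\ge0}\frac{|b_{11}(n)|}{\|B^n\|}>0.\tag{7.1}$$

Indeed, under domination $E=\mathbb Re_1$ after a letter $A$, and $F=\mathbb Re_2$ before one. Then (7.1) follows from (4.2) and transversality.

Conversely, assume (7.1). Take $E=\mathbb RB^ne_1$ for a past ending with exactly $n$ letters $B$. Take $F=\mathbb RB^{-n}e_2$ for a future beginning with exactly $n$ letters $B$. As $n\to\infty$ these lines tend to the two eigenlines of $B$, which we use for $n=\infty$. The two families are transverse by (7.1). Inequality (2.3) holds for the powers of $B$, and every word containing $A$ annihilates $F$.

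In the notation of [1], condition (7.1) describes the hyperbolic cases I and II with $\sigma\neq0$, $\delta\ne0$ and no vanishing $b_{11}(n)$. Every other such product with finite exponent is a point of discontinuity. For $\det B>0$, this agrees with [11].

The family in section 6 of [1] has $b_{11}(n)=\cosh n\sigma-\cosh\alpha\,\sinh n\sigma$. Thus $\gamma=-\infty$ at the points $\alpha_n>0$ defined by $\cosh\alpha_n=\coth n\sigma$. By upper semicontinuity, $\gamma(\alpha)\to-\infty$ as $\alpha\to\alpha_n$; the finite limit stated in [1] comes from a sign error in its formula (6.3). The jump occurs instead at $\alpha=0$, where $\gamma$ is finite and the $\alpha_n$ accumulate.

**Example II: mixed ranks in dimension three**

Consider the Bernoulli product of
$$A=\operatorname{diag}(2,1,0),\qquad B(t)=\operatorname{diag}(1,2,t),$$
with probabilities $p$ and $1-p$, where $0<p<1$. For every $t$,
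$$\gamma=\max(p,1-p)\log2.$$

The index $k=3$ is excluded because $A$ is singular. The index $k=1$ is excluded because the two largest singular values of $(AB)^n$ are equal.

If $|t|<1$, the constant splitting $E=\mathbb Re_1\oplus\mathbb Re_2$, $F=\mathbb Re_3$ is 2-dominated. If $|t|\ge1$, no splitting is 2-dominated. Indeed, after a letter $A$ we must have $E=\operatorname{Im}A$, so $m(B^n|_E)=1$, whereas $B^n$ contracts no vector.

Although $\gamma$ is constant along this family, Theorem 2.2 shows that the law is a point of continuity exactly when $|t|<1$. For $|t|\ge1$, arbitrarily small perturbations of the law make $\gamma$ equal to $-\infty$. None of the continuity results quoted in the introduction covers the range $0<|t|<1$.

## References

[1] R. Lima and M. Rahibe, *Exact Lyapunov exponent for infinite products of random matrices*, J. Phys. A 27 (1994); arXiv:chao-dyn/9407013.

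[2] S. Pincus, *Strong laws of large numbers for products of random matrices*, Trans. Amer. Math. Soc. 287 (1985).

[3] A. Fan and E. Verbitskiy, *Computation of Lyapunov exponents of matrix products*, preprint (2025).

[4] C. Bocker-Neto and M. Viana, *Continuity of Lyapunov exponents for random two-dimensional matrices*, Ergodic Theory Dynam. Systems 37 (2017).

[5] E. Malheiro and M. Viana, *Lyapunov exponents of linear cocycles over Markov shifts*, Stoch. Dyn. 15 (2015).

[6] A. Avila, A. Eskin and M. Viana, *Continuity of the Lyapunov exponents of random matrix products*, arXiv:2305.06009.

[7] P. G. Barrientos, *Pointwise Hölder continuity of Lyapunov exponents of random matrix products*, arXiv:2610.12698.

[8] D. Ruelle, *Analyticity properties of the characteristic exponents of random matrix products*, Adv. Math. 32 (1979).

[9] P. Duarte and C. Freijo, *Continuity of the Lyapunov exponents of non-invertible random cocycles with constant rank*, arXiv:2210.14851.

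[10] P. Duarte and T. Graxinha, *Hölder continuity of Lyapunov exponents for non-invertible and non-compact random cocycles*, arXiv:2506.04124.

[11] P. Duarte, M. Durães, T. Graxinha and S. Klein, *Random 2D linear cocycles I: dichotomic behavior*, arXiv:2503.21050.

[12] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

[13] R. Mañé, *An ergodic closing lemma*, Ann. of Math. 116 (1982).

[14] J. Bochi and I. D. Morris, *Continuity properties of the lower spectral radius*, Proc. London Math. Soc. 110 (2015).

[15] H. Furstenberg and Y. Kifer, *Random matrix products and measures on projective spaces*, Israel J. Math. 46 (1983).

[16] É. Le Page, *Théorèmes limites pour les produits de matrices aléatoires*, Lecture Notes in Math. 928 (1982).

[17] Y. Peres, *Analytic dependence of Lyapunov exponents on transition probabilities*, Lecture Notes in Math. 1486 (1991).
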